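# Global weak solutions of the three-dimensional Ericksen–Leslie equations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct global weak solutions of the Ericksen–Leslie equations in three dimensions for all finite-energy initial data. The director has unit length, the Frank constants are arbitrary, and the full Leslie stress is included. The elastic force is written in terms of the molecular field, and the equations contain no defect measure. The solutions satisfy the energy inequality and weak–strong uniqueness. We also prove that the Ginzburg–Landau approximation of the simplified system subconverges to such a solution, globally in time. The proofs rest on two new results. The first is an ε-regularity theorem for anisotropic energies that needs no monotonicity formula. The second is a three-dimensional concentration–cancellation theorem: elastic energy may concentrate, but the concentrated part exerts no force on a viscous fluid.

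## 1. Introduction

### 1.1 The equations

Let $\Omega$ be $\mathbb T^3$ or a bounded Lipschitz domain in $\mathbb R^3$. In the second case we impose $v=0$ and $d=d_0$ on $\partial\Omega$. Let $\mathbf H$ and $\mathbf V$ be the closures of the divergence-free test fields in $L^2$ and $H^1$. Write $\Pi_z=\mathrm{Id}-z\otimes z$.

The elastic energy is $E(d)=\int W(d,\nabla d)$. Here $W(z,P)$ is a quadratic form in $P\in\mathbb R^{3\times3}$, smooth in $z$ and positive definite for $|z|=1$. This includes the Oseen–Frank density
$$2W=k_1(\operatorname{div}d)^2+k_2(d\cdot\operatorname{curl}d)^2+k_3|d\times\operatorname{curl}d|^2+k\big(\operatorname{tr}(\nabla d)^2-(\operatorname{div}d)^2\big)$$
for all $k_1,k_2,k_3>0$. Indeed, the last term is a null Lagrangian, so we may take $k=\min k_i$.

Let $\mathsf Dv$ and $\mathsf Av$ be the symmetric and antisymmetric parts of $\nabla v=(\partial_jv_i)$. With $\iota=1$, put
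$$L_dv=(v\cdot\nabla)d-\iota(\mathsf Av)d,\qquad N=\partial_td+L_dv,\qquad X=(\mathsf Dv,N).$$
Let $\alpha_1,\dots,\alpha_6$ be the Leslie coefficients and $\gamma_1=\alpha_3-\alpha_2$. We assume Parodi's relation $\gamma_2:=\alpha_6-\alpha_5=\alpha_2+\alpha_3$. We also assume that the dissipation form
$$\mathcal B_d(X,X)=\alpha_1(d\cdot Dd)^2+\alpha_4|D|^2+(\alpha_5+\alpha_6)|Dd|^2+2\gamma_2N\cdot\Pi_dDd+\gamma_1|N|^2$$
is positive definite in $X=(D,N)$, for $|d|=1$ and $D$ symmetric and traceless. Define $g=g_d(X)$ and $\sigma=\sigma_d(X)$ by
$$g\cdot\xi=\mathcal B_d(X,(0,\xi)),\qquad \sigma:\nabla\phi=\mathcal B_d\big(X,(\mathsf D\phi,-\iota(\mathsf A\phi)d)\big).$$
Then $g=\gamma_1N+\gamma_2\Pi_dDd$, and for $N\perp d$ the tensor $\sigma$ is Leslie's stress
$$\alpha_1(d\cdot Dd)\,d\otimes d+\alpha_2N\otimes d+\alpha_3d\otimes N+\alpha_4D+\alpha_5Dd\otimes d+\alpha_6d\otimes Dd .$$
The Ericksen–Leslie equations are (see [St, Chapter 4])
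$$\partial_tv+(v\cdot\nabla)v+\nabla p=\operatorname{div}\sigma-(\nabla d)^{T}g,\qquad \operatorname{div}v=0,\tag{1.1}$$
$$g=\Pi_d(\operatorname{div}W_P-W_z),\qquad |d|=1.\tag{1.2}$$
Everything below also applies to Lin's *simplified system*, in which $\iota=0$, $W=\frac12|P|^2$ and $\mathcal B(X,X)=2|D|^2+|N|^2$.

**Definition.** Let $v_0\in\mathbf H$ and $d_0\in H^1(\Omega;\mathbb S^2)$. A *weak solution* is a weakly continuous curve $(v,d):[0,\infty)\to\mathbf H\times H^1(\Omega;\mathbb S^2)$ that takes the initial and boundary data, has $v\in L^2_{\rm loc}([0,\infty);\mathbf V)$ and $N\in L^2$, and satisfies the following.

- Equation (1.1) holds against divergence-free test fields.
- For a.e. $t$, $E'(d)[\zeta\times d]=-\int g\cdot(\zeta\times d)$ for all $\zeta\in C_c^\infty(\Omega;\mathbb R^3)$.
- With $\mathcal E=\frac12\|v\|_2^2+E(d)$, we have $\mathcal E(t)+\int_0^t\!\int\mathcal B_d(X,X)\le\mathcal E(0)$ for all $t$.

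The force $(\nabla d)^Tg$ belongs to $L^2_tL^1_x$.

### 1.2 Previous results

In two dimensions, global weak solutions are due to Lin–Lin–Wang [LLW] and Hong [H] for the simplified system, and to [HLW, WW] for general systems. Kortum [K] proved global subconvergence of the Ginzburg–Landau approximation of Lin–Liu [LL],
$$\begin{aligned}&\partial_tv+(v\cdot\nabla)v+\nabla p-\Delta v=-\operatorname{div}\big((\nabla d)^T\nabla d\big),\qquad\operatorname{div}v=0,\\ &\partial_td+(v\cdot\nabla)d=\Delta d+\epsilon^{-2}(1-|d|^2)d.\end{aligned}\tag{1.3}$$
He used the concentration–cancellation method of DiPerna–Majda [DM]. See also [DHW].

In three dimensions, the best large-data result is that of Lin–Wang [LW1]. It treats the simplified system when $d_0$ takes values in a hemisphere, which excludes concentration. The same restriction appears in the recent paper [BN]. For general data there are measure-valued and energy-variational solutions [La1, LR], and the Ginzburg–Landau approximation converges as long as a strong solution exists [FHM]. Global existence of weak solutions and the limit in (1.3) are discussed as open problems in [LW2]. The former is still listed as open in [DLS], even for the simplified system.

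### 1.3 Results

Let $S(z,P)_{ij}=W\delta_{ij}-P_i\cdot W_{P_j}$, where $P_i$ stands for $\partial_id$. Then $\operatorname{tr}S=W$. Wherever $d$ is of class $H^2$, equation (1.2) gives
$$\operatorname{div}S(d,\nabla d)=-(\nabla d)^Tg.\tag{1.4}$$

**Theorem A.** *For every $v_0\in\mathbf H$ and $d_0\in H^1(\Omega;\mathbb S^2)$ there is a global weak solution of (1.1)–(1.2). For a.e. $t$ it satisfies $d(t)\in H^2_{\rm loc}(\Omega\setminus\Sigma_t)$, where $\Sigma_t$ is relatively closed and $\mathcal H^1(\Sigma_t)<\infty$.*

*If there is a solution that is smooth on $\overline\Omega\times[0,T]$, then every weak solution with the same data coincides with it on $[0,T]$.*

**Theorem B.** *Let $(v_\epsilon,d_\epsilon)$ be weak solutions of (1.3) with these data that satisfy the energy inequality. As $\epsilon\to0$, a subsequence converges in $L^2_{\rm loc}$ to a weak solution of the simplified system.*

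*Moreover, for every $\eta>0$ the simplified system has a weak solution with these data such that, for all divergence-free test fields $\phi$,*
$$\Big|\iint S(d,\nabla d):\nabla\phi-\phi\cdot(\nabla d)^Tg\,\Big|\le\eta\int\|\nabla\phi(t)\|_\infty\,dt.\tag{1.5}$$

**On the formulation.** We use the elastic force $-(\nabla d)^Tg$, as in [St] and in the definition of weak solutions for penalized models in [EL]. The papers [K, LW1] use $\operatorname{div}S$ instead. For the solutions of Theorem A the two agree outside $\Sigma_t$. We do not prove (1.4) across $\Sigma_t$, so existence in the exact stress form remains open. Identity (1.4) is not preserved under weak limits, even of stationary harmonic maps $B^3\to\mathbb S^2$ [DLL]. Our main point is that the force in (1.1) does pass to the limit.

The two main tools are Theorems 3.1 and 4.1. The first shows that concentration is at least as dense as a line. The second exploits a form of Stokes' paradox: a line cannot drag a viscous fluid with finite dissipation.

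## 2. Stationary maps

Let $U\subset\mathbb R^3$ be open, $u\in H^1(U;\mathbb S^2)$ and $h\in L^2(U;\mathbb R^3)$ with $h\cdot u=0$. We call $u$ *stationary with field $h$* if
$$E'(u)[\xi]=-\int h\cdot\xi\qquad\text{and}\qquad \operatorname{div}S(u,\nabla u)=-(\nabla u)^Th .$$
The first identity is required for all compactly supported $\xi\in H^1\cap L^\infty$ with $\xi\cdot u=0$. Testing it with $\Pi_u\xi$ gives
$$\operatorname{div}(a(u)\nabla u)=b(u)[\nabla u,\nabla u]+h.\tag{2.1}$$
Here $a$ and $b$ are smooth, and $a(z)P=\Pi_zW_P(z,\Pi_zP)+(z\otimes z)P$ is uniformly positive definite.

We call $u$ *tame* if it is continuous near every point $x$ at which $\liminf_{r\to0}r^{-1}\int_{B_r(x)}|\nabla u|^2=0$. This condition is purely qualitative, and continuous maps satisfy it. A tame map is continuous near $\mathcal H^1$-almost every point. The next two lemmas use classical arguments.

**Lemma 2.1.** *There is $\kappa=\kappa(W)>0$ with the following property. If $u$ solves (2.1), $\operatorname{osc}_{B_r}u\le\kappa$ and $r\int_{B_r}|h|^2\le1$, then*
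$$\int_{B_{r/2}}|\nabla^2u|^2\le C\int_{B_r}\big(r^{-2}|\nabla u|^2+|h|^2\big).$$

*Proof.* Let $r=1$ and let $\bar u$ be the mean of $u$. Test (2.1) with $(u-\bar u)\varphi^2$, where $\varphi\in H^1_0\cap L^\infty$. Since $\int|h|\varphi^2\le C\|\nabla\varphi\|_2^2$, for small $\kappa$ we obtain
$$\int|\nabla u|^2\varphi^2\le C\kappa\int|\nabla\varphi|^2.\tag{2.2}$$
Let $\delta u$ be a difference quotient, $u'$ the corresponding translate of $u$, and $\chi$ a cutoff. Testing the differenced equation with $\chi^2\delta u$ gives
$$\int\chi^2|\nabla\delta u|^2\le C\int(|\nabla u|^2+|\nabla u'|^2)\chi^2|\delta u|^2+C\int_{B_1}(|\nabla u|^2+|h|^2).$$
Apply (2.2) to $u$ and $u'$ with $\varphi=\chi|\delta u|$, and absorb. ∎

**Lemma 2.2.** *Let $F\in L^2$. If $u$ minimizes $E(u)+\int F\cdot u$ among $\mathbb S^2$-valued maps under compactly supported changes, then $u$ is tame and stationary with field $\Pi_uF$.*

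*Proof.* Stationarity follows from outer and inner variations. For tameness we follow Hardt–Kinderlehrer–Lin [HKL]. Their projection lemma states that if $w\in H^1(B;\mathbb R^3)$ has $\mathbb S^2$-valued trace, then some $\tilde w\in H^1(B;\mathbb S^2)$ has the same trace and $\|\nabla\tilde w\|_2\le C\|\nabla w\|_2$. Apply it to $w=u-\chi(u-\bar u)$. Minimality, hole filling and the standard iteration lemma give
$$\int_{B_r}|\nabla u|^2\le Cr^{-2}\int_{B_{2r}}|u-\bar u|^2+C\|F\|_2\,r^{3/2}.\tag{2.3}$$

Put $\psi(x,r)=r^{-1}\int_{B_r(x)}|\nabla u|^2+r^{1/4}$, and suppose $\psi_n=\psi(x_n,r_n)\to0$. Subtract the mean from $u(x_n+r_n\cdot)$ and divide by $\sqrt{\psi_n}$. By (2.1), these functions subconverge in $L^2(B_1)$ to a solution of a constant-coefficient elliptic system, with Dirichlet integral at most 1. So (2.3) gives, for small $\lambda$,
$$\limsup_n\psi(x_n,\lambda r_n)/\psi_n\le C\lambda^2+\lambda^{1/4}.$$
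Fix $\lambda$ so that the right side is less than $\frac12$. Then $\psi(x,\lambda r)\le\frac12\psi(x,r)$ whenever $\psi(x,r)$ lies below a threshold depending on $u$. This condition is open in $x$. Iteration and Morrey's lemma prove tameness. ∎

## 3. ε-regularity without monotonicity

Define the scale-invariant quantity
$$\Theta(x,r)=\frac1r\int_{B_r(x)}|\nabla u|^2+\Big(r\int_{B_r(x)}|h|^2\Big)^{1/2}.$$

**Theorem 3.1.** *There is $\varepsilon_0=\varepsilon_0(W)\in(0,1)$ such that every tame stationary map on $B_r(x)$ with $\Theta(x,r)\le\varepsilon_0$ satisfies $\operatorname{osc}_{B_{r/10}(x)}u\le\kappa$.*

If the theorem fails, we find a concentration line of very small density. On a typical transversal plane its energy is spread over many scales. The line also transmits a definite force through many nearby planes. We show that these two facts are incompatible.

*Proof.* **Step 0: normalization and blow-ups.** Call $B_r(x)$ *rough* if $\operatorname{osc}_{B_{r/10}(x)}u>\kappa$. Suppose there are rough balls with arbitrarily small $\Theta$.

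If the concentric half of a rough ball contains a rough ball whose $\Theta$ is less than half as large, pass to that ball. This process stops. Otherwise the balls would shrink to a point of zero lower density, near which $u$ is continuous.

After rescaling we obtain tame stationary maps $u_k$ on $B_2$ such that:

- $B_2$ is rough and $\theta_k:=\Theta(0,2)\to0$;
- every rough ball in $B_1$ has $\Theta\ge\theta_k/2$.

Put $\mu_k=\theta_k^{-1}|\nabla u_k|^2dx$. Then $\mu_k(B_2)\le2$ and $\|h_k\|_2\le\theta_k$.

Let $\rho_k(x)$ be the supremum of the radii $r$ with $B_r(x)\subset B_2$ and $\operatorname{osc}_{B_r(x)}u_k\le\kappa$, or zero if there are none. This function is 1-Lipschitz, and by tameness it vanishes only on an $\mathcal H^1$-null set. The second property above gives
$$\mu_k(B_r(x))\ge r/4\qquad\text{if }B_r(x)\subset B_1\text{ and }10\rho_k(x)<r\le\tfrac1{16}.\tag{3.1}$$

Consider rescalings $\tilde u_n=u_{k_n}(y_n+r_n\cdot)$ on a fixed ball $B$, where $k_n\to\infty$, $r_n\le1$ and $y_n+r_nB\subset B_1$. Set
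$$w_n=\theta_{k_n}^{-1/2}(\tilde u_n-\text{mean}),\qquad S_n=\theta_{k_n}^{-1}S(\tilde u_n,\nabla\tilde u_n),$$
and assume that $\|\nabla w_n\|_2$ is bounded. Along a subsequence, $\tilde u_n$ tends in $L^2$ to a constant $z\in\mathbb S^2$, $w_n\rightharpoonup w$ in $H^1$, and $|\nabla w_n|^2dx\rightharpoonup\mu$. The rescaled functions $\rho_{k_n}$ converge to some $\rho$, possibly $\rho\equiv\infty$. Let $\Sigma=\{\rho=0\}$. We record four facts.

(a) By (2.1), $\operatorname{div}(a(z)\nabla w)=0$, so $w$ is smooth. By Lemma 2.1, $w_n$ is eventually bounded in $H^2$ near each compact subset of $B\setminus\Sigma$.

(b) By (3.1), $\mu(\overline B_s(x))\ge s/4$ for $x\in\Sigma$ and small $s$. Hence $|\Sigma|=0$. If $\mu(\{|x_1-s|<t\})\le Kt$ for all $t$, then $\Sigma\cap\{x_1=s\}$ is finite.

(c) We have $\|\operatorname{div}S_n\|_1\to0$ and, along a subsequence, $S_n\rightharpoonup S(z,\nabla w)\,dx+R$ with $R$ carried by $\Sigma$. The smooth term is divergence-free off $\Sigma$, hence everywhere. Therefore $\operatorname{div}R=0$. Also $\operatorname{tr}R\ge c\,\mu|_\Sigma$, so the support of $\operatorname{tr}R$ is $\Sigma$.

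(d) For $\phi\in C_c^\infty(B;\mathbb R^3)$, the flux $F_n(s)=\int_{\{x_1=s\}}\phi\cdot S_ne_1$ satisfies
$$F_n'(s)=\int_{\{x_1=s\}}\big(S_n:\nabla\phi+\phi\cdot\operatorname{div}S_n\big).$$
So $F_n$ is bounded in $W^{1,1}(\mathbb R)$ and converges in $L^1$.

**Step 1: choice of a cylinder.** Apply (a)–(d) to $u_k$ itself on $B_1$. The set $\Sigma$ meets $\overline B_{1/5}$, since otherwise (a) would give $\operatorname{osc}_{B_{1/5}}u_k\to0$. So $R\ne0$ in $B_{1/4}$.

After relabelling the axes, there is $\phi\in C_c^\infty(B_{1/4};\mathbb R^3)$ such that the projection $F^R$ of $\phi\cdot Re_1$ to the $x_1$-axis is nonzero. It is a $BV$ function, because $\operatorname{div}R=0$. Choose a continuity point $s_0$ with $F^R(s_0)\neq0$ at which the maximal function of the projection of $\mu$ is finite. By (b), $\Sigma\cap\{x_1=s_0\}$ is finite.

We can therefore choose a centred disc $\mathbb D\subset\mathbb R^2$ of radius in $(\frac14,\frac12)$, an interval $I\subset(-\frac14,\frac14)$ around $s_0$, and $c_1\in(0,1)$ such that
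$$\inf_I|F^R|>0,\qquad \rho_k\ge c_1\ \text{ on }I\times\partial\mathbb D\ \text{ for large }k.$$
Define
$$m_k(s,r)=\theta_k^{-1}\int_{(\{s\}\times\mathbb D)\cap\{0<\rho_k<r\}}|\nabla u_k|^2\,d\mathcal H^2 .$$
Such slice energies are invariant under rescaling. After decreasing $c_1$, for every fixed $r>0$ and large $k$ we have
$$|\{s\in I:m_k(s,r)\ge c_1\}|\ge\tfrac34|I|.\tag{3.2}$$
To see this, apply (d) to $\chi\phi$. Here $0\le\chi\le1$, $\chi=1$ on $\Sigma\cap\operatorname{spt}\phi$, and $\operatorname{spt}\chi\subset\{\rho<r/2\}$ has small measure. The fluxes are bounded by $Cm_k(s,r)$ with $C$ independent of $\chi$, and their limit is as close to $F^R$ in $L^1$ as we wish.

By the maximal inequality we can fix $K$ so that the set
$$G_k=\{s\in I:\mu_k(\{|x_1-s|<t\})\le Kt\ \text{ for all }t>0\}$$
has measure at least $\frac34|I|$.

**Step 2: no single scale carries energy.** *For all $M\ge2$ and $\beta>0$ there is $r_0\in(0,c_1/4)$ such that, for large $k$,*
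$$m_k(s,r)\le m_k(s,r/M)+\beta\qquad(s\in G_k,\ r\le r_0).\tag{3.3}$$

By (3.1) and the definition of $G_k$, at most $4K$ disjoint balls of radius $20r$ are centred in $(\{s\}\times\mathbb D)\cap\{\rho_k<r\}$. So $4K$ balls of radius $40r$ centred in this set cover it.

If the claim fails, there are $k_n\to\infty$, $r_n\to0$ and balls of this kind in which the slice of $\{\rho_{k_n}\ge r_n/M\}$ has normalized energy at least $\beta/(4K)$. Blow up at their centres by the factor $r_n$. The limit $w$ is an entire solution with $\int_{B_L}|\nabla w|^2\le KL$ for all $L$. By Liouville's theorem, $\nabla w=0$. By (a) and compactness of the trace, the slice energies tend to zero. This is a contradiction.

**Step 3: force is transmitted through nearby planes.** *There is $\delta\in(0,c_1)$ such that the following holds for large $k$. If $s\in G_k$, $y\in\{s\}\times\overline{\mathbb D}$, $0<\ell<c_1/4$ and $\rho_k(y)\le\delta\ell$, then $(s-\ell,s+\ell)$ contains an interval of length $\delta\ell$ on which $m_k(\cdot,2\ell)\ge\delta$ almost everywhere.*

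The ball $B_\ell(y)$ lies in $B_1\cap(\mathbb R\times\mathbb D)\cap\{\rho_k<2\ell\}$. Suppose the claim fails along $\delta_n\to0$ and $k_n\to\infty$, and rescale these balls to the unit ball. In the limit $0\in\Sigma$, and $\Sigma\cap\{x_1=0\}$ is finite by (b).

We claim that $Re_1\ne0$. Choose nonnegative cutoffs $\psi(x_1)$ and $\chi(x_2,x_3)$, equal to one near the origin, such that $\psi\chi$ is supported in $B_1$ and $\psi\nabla\chi=0$ on $\Sigma$. This is possible because $\Sigma$ is closed and meets $\{x_1=0\}$ in a finite set. If $Re_1=0$, testing $\operatorname{div}R=0$ with $\psi\chi x$ gives $\int\psi\chi\,d(\operatorname{tr}R)=0$. This contradicts (c).

So for some $\phi$ the fluxes $F_n$ have a nonzero limit $F$. Pass to a subsequence and pick $s_1\in(-1,1)$ with $F_n(s_1)\to F(s_1)\ne0$ and $\mu(\{x_1=s_1\})=0$. By (d), for large $n$ the variation of $F_n$ on a fixed small interval around $s_1$ is at most $|F(s_1)|/3$. Thus $|F_n|\ge|F(s_1)|/2$ on that interval. Since $|F_n|$ is at most a constant times the slice energy, this contradicts the assumed failure.

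**Step 4: porosity.** Let $M$ be large, and take $r_0$ from Step 2 with $\beta=\delta/4$. Fix a large $k$ and put $\rho_*(s)=\min_{\{s\}\times\overline{\mathbb D}}\rho_k$. For $r\in\{r_0,r_0/2,r_0/4,\dots\}$ define
$$E_r=\{s\in G_k:\ m_k(s,r)<\delta,\ \rho_*(s)\le r/M\}.$$
We claim that every interval $I'$ of length $r$ satisfies
$$|E_r\cap I'|\le\omega(M)\,r,\tag{3.4}$$
where $\omega$ depends only on $\delta$, and $\omega(M)\to0$ as $M\to\infty$.

Fix an integer $p\ge9/\delta$. Divide any interval of length $L\in[3r/(M\delta),r]$ into $p$ equal parts. Then one part meets $E_r$ in a null set. This is clear if $E_r$ misses the middle third. Otherwise it follows from Step 3, applied with $\ell=L/3$ at a point of $E_r$ in the middle third. Iterating gives (3.4) with $\omega(M)=(1-1/p)^{\lfloor\log_p(M\delta/3)\rfloor}$.

**Step 5: the contradiction.** Let $Y=\bigcup_rY_r$, where
$$Y_r=(E_r\times\mathbb D)\cap\{r/2\le\rho_k<r\}.$$
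Cover $Y_r$ by balls $B_{r/8}(x_i)$ centred at a maximal $r/8$-separated subset of $Y_r$. On $B_{r/4}(x_i)$ we have $r/4\le\rho_k\le5r/4$, so these larger balls have bounded overlap over all $i$ and $r$. By (3.4), $|Y_r\cap B_{r/8}(x_i)|\le\omega(M)r^3$. Hölder's inequality, the embedding $H^1\subset L^6$ and Lemma 2.1 give
$$\int_{Y_r\cap B_{r/8}(x_i)}|\nabla u_k|^2\le C\omega(M)^{2/3}\int_{B_{r/4}(x_i)}\big(|\nabla u_k|^2+r^2|h_k|^2\big).$$
Summing, $\mu_k(Y)\le C\omega(M)^{2/3}$.

On the other hand, by (3.2) and tameness, the set of $s\in G_k$ with $m_k(s,r_0)\ge\delta$ and $\rho_*(s)>0$ has measure at least $|I|/2$. Fix such an $s$. Let $r_1$ be the largest of our radii with $m_k(s,r_1)<\delta$, and $r_2$ the largest with $r_2/M<\rho_*(s)$. By (3.3),
$$m_k(s,r_1)\ge3\delta/4,\qquad m_k(s,r_2)\le\delta/4.$$
We have $s\in E_r$ whenever $r_2<r\le r_1$. So the slice of $Y$ at $s$ contains the slice of $\{r_2\le\rho_k<r_1\}$, whose normalized energy is at least $\delta/2$. Therefore $\mu_k(Y)\ge\delta|I|/4$.

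Since $\delta$ and $I$ do not depend on $M$, the two bounds contradict each other for large $M$. ∎

## 4. Concentration–cancellation

Let $U\subset\mathbb R^3$ be a ball and $I$ a bounded open interval. Suppose $d_k\to d$ in $L^2(U\times I;\mathbb R^3)$. Assume there are functions $e_k\ge|\nabla d_k|^2$ and $h_k$, and constants $C_0,\varepsilon_*>0$, with the following properties.

**(H1)** $\|e_k\|_{L^\infty_tL^1_x}+\|h_k\|_{L^2}\le C_0$.

**(H2)** $\int_{I\cap(I-s)}\|d_k(t+s)-d_k(t)\|_2\,dt\le C_0|s|^{3/4}$ for all $s$.

**(H3)** For a.e. $t$ there is a matrix field $S$ on $U$ with $|S|\le C_0e_k\le C_0^2\operatorname{tr}S$ and $|\operatorname{div}S|\le|h_k|\sqrt{e_k}$.

**(H4)** For a.e. $t$: if $B_R(x)\subset U$, $R\le1$ and $\int_{B_R(x)}(e_k+|h_k|^2)\le\varepsilon_*R$, then every ball $B_s(y)\subset B_{R/10}(x)$ satisfies
$$s^2\int_{B_{s/2}(y)}|\nabla^2d_k|^2\le C_0\int_{B_s(y)}(e_k+|h_k|^2).\tag{4.1}$$

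**Theorem 4.1.** *Assume (H1)–(H4). Let $f_k$, $\sigma_k$ and $V_k$ be bounded in $L^1$, $L^2$ and $L^2_tH^1_x$ respectively, and suppose that*
$$\iint f_k\cdot\Psi=\iint\sigma_k:\nabla\Psi-V_k\cdot\partial_t\Psi\tag{4.2}$$
*for all divergence-free $\Psi\in C_c^\infty(U\times I)$. Then for each compact $K\subset U\times I$ there are sets $Z_k$ with $|Z_k|\to0$ such that*
$$\mathbf 1_{Z_k^c}\nabla d_k\to\nabla d\ \text{ in }L^2(K),\qquad \mathbf 1_{Z_k}f_k\to0\ \text{ in distributions.}$$

*Proof.* We may take $K=K'\times I'$, with $I'$ a compact interval. Fix $\beta>0$ and omit the index $k$ until Step 5. We choose constants $\Lambda,\vartheta,n,l_0,J$, in this order and independently of $k$. Put $J_0=J-l_0-n$. Set
$$\mu=(1+e+|h|^2+|f|)\,dx\,dt,\qquad f\,dx\,dt=H\mu .$$
The mass of $\mu$ is bounded and $|H|\le1$.

We use the dyadic grid of $\mathbb R^3$, shifted by a vector chosen in Step 4. A *cell* of generation $j$ is a product $Q=q\times I_Q$ of a dyadic cube of side $r=2^{-j}$ and a dyadic interval of length $r^2$. We consider cubes that meet $K'$ and cells that meet $K$, of generations $j\ge J_0$. For large $J$ these cells lie in a fixed compact subset of $U\times I$. Let $H_Q$ be the $\mu$-average of $H$ over $Q$.

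**Step 1: heavy cells carry little energy.** Let $Z'$ be the union of the cells with $\mu(Q)>\Lambda r^3$. Consider the maximal such cells. They show that the time section of $Z'$ is covered by balls of total radius $\varsigma(t)$, where $\int\varsigma\,dt\le C/\Lambda$.

Fix a time and a finite subfamily of these balls, of total radius $\varsigma$. We use the ball construction of Jerrard and Sandier [SS, Theorem 4.2], which works in any dimension. Merge intersecting balls without increasing the total radius. Then expand all balls concentrically at the rate $dr/d\lambda=r$, merging them whenever they touch. The union increases with $\lambda$, and the total radius is at most $\varsigma\exp\lambda$.

Let $m(\lambda)$ be the integral of $e$ over the union. Testing $\operatorname{div}S$ with $x-x_0$ on each ball $B_r(x_0)$ and using (H3), we get
$$m'\ge\alpha m-C\varsigma\exp(\lambda)\|\operatorname{div}S\|_1$$
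for some $\alpha=\alpha(C_0)\in(0,1]$. For small $\varsigma$, integrate until $\exp\lambda=\varsigma^{-1/2}$. The balls stay in $U$, and we obtain
$$m(0)\le C\min(1,\varsigma)^{\alpha/2}\big(1+\|h(t)\|_2\big).$$
If $\varsigma$ is not small, the energy of the section of $Z'$ obeys this bound by (H1). Exhausting the family and integrating in time gives $\iint_{Z'}e\le C\Lambda^{-\alpha/2}$. Fix $\Lambda$ so that
$$\iint_{Z'}e\le\beta.\tag{4.3}$$

**Step 2: active cells.** Let $\vartheta\le1/8$ be a power of $2$. Call a cell $Q$ *active* if $\mu(Q)\le\Lambda r^3$ and some point $x_0$ of the concentric half-cube of $q$ satisfies
$$\mu\big(B_{\vartheta r}(x_0)\times I_Q^{\rm mid}\big)\ge\tfrac14\varepsilon_*\vartheta r^3.$$
Here $I_Q^{\rm mid}$ is the middle half of $I_Q$. We show that, for suitable $\vartheta$,
$$\sum_{Q\text{ active}}|H_Q|^2\mu(Q)\le C_1,\tag{4.4}$$
with $C_1$ independent of $n$, $J$ and the shift.

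Choose a unit vector $\nu$ with $H_Q=|H_Q|\nu$. Let $\chi\in C_c^\infty(B_{1/5})$ equal one on $B_{1/8}$, and put
$$A(x)=\chi(x)\frac{\nu\times x}{|x|^2+\vartheta^2}.$$
On $B_{1/8}$, direct computation gives $\nu\cdot\operatorname{curl}A\ge2\vartheta^2(|x|^2+\vartheta^2)^{-2}$. Elsewhere $|\operatorname{curl}A|$ is bounded by an absolute constant. Define
$$A_Q=r\,\eta_Q(t)\,A\big((x-x_0)/r\big),\qquad\Psi_Q=\operatorname{curl}A_Q,$$
where $\eta_Q$ is a standard cutoff in $I_Q$ equal to one on $I_Q^{\rm mid}$. Then $\Psi_Q$ is supported in $Q$, and
$$\int\nu\cdot\Psi_Q\,d\mu\ge\Big(\frac{\varepsilon_*}{8\vartheta}-C\Lambda\Big)r^3\ge r^3$$
once $\vartheta$ is small enough. Fix such a $\vartheta$. By (4.2),
$$r^3|H_Q|\le\iint\big(\sigma:\nabla\Psi_Q-\operatorname{curl}V\cdot\partial_tA_Q\big)-\int_Q(H-H_Q)\cdot\Psi_Q\,d\mu.\tag{4.5}$$

We use the following Bessel inequality. Let $m$ be a finite measure, $F\in L^2(m)$, and $F_Q$ the $m$-average of $F$ over $Q$. Suppose that $\psi_Q$ oscillates by at most $2^{-l}$ on each subcell $l$ generations below $Q$, for all $l\ge0$. Then
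$$\sum_Q\frac1{m(Q)}\Big|\int_Q(F-F_Q)\cdot\psi_Q\,dm\Big|^2\le4\|F\|_{L^2(m)}^2.\tag{4.6}$$
Indeed, if $Q$ has generation $j$, expand $F-F_Q$ on $Q$ into its martingale differences $F^{(j+l)}$, $l\ge0$. The $l$-th term contributes at most $2^{-l}m(Q)^{1/2}\|F^{(j+l)}\|_{L^2(Q,m)}$ to the integral. Cauchy–Schwarz and orthogonality give (4.6).

Up to a constant depending on $\vartheta$, the functions $r\nabla\Psi_Q$, $r\partial_tA_Q$ and $\Psi_Q$ satisfy the oscillation bound. The first two have Lebesgue mean zero, and $|Q|=r^5$. Apply (4.6) with Lebesgue measure to the first two terms of (4.5), and with $\mu$ to the last. This bounds $\sum r^3|H_Q|^2$, and (4.4) follows.

**Step 3: concentration persists in time.** Let $\mathbb E_j$ denote averaging over spatial cubes of generation $j$. For $q$ of generation $j$ put
$$a(q,t)=\int_q|(\mathbb E_{j+1}-\mathbb E_j)\nabla d(t)|^2 .$$
From now on, sums over $q$ run over generations $j\ge J$. Let $n\ge20$. Call $(q,t)$ *quiet* if the hypothesis of (H4) holds at time $t$ on a ball concentric with $q$, with some dyadic radius $R\ge n2^{-j}$.

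At time $t$, let $\varrho(y)$ be the supremum of those $s\le1$ for which $B_s(y)\subset U$ and (4.1) holds for all balls in $B_s(y)$. This function is 1-Lipschitz, so a Whitney covering gives
$$\int_{\{\varrho>0\}}\varrho^2|\nabla^2d|^2\le C\int_U(e+|h|^2).$$
On a quiet cube, $\varrho\ge n2^{-j}/20$. Poincaré's inequality gives $a(q,t)\le C4^{-j}\int_q|\nabla^2d|^2$. Summing a geometric series,
$$\int_I\sum_{(q,t)\text{ quiet}}a(q,t)\,dt\le Cn^{-2}.\tag{4.7}$$

Choose $l_0$ with $\vartheta2^{l_0}\ge n$. For $l_0<l\le l_0+n$, let $Q^l=q^l\times I^l$ be the cell of generation $j-l$ that contains $q\times\{t\}$. Let $p_l(q,t)$ be the fraction of times $t'\in I^l$ for which $(q,t')$ is quiet.

The divergence theorem and the trace inequality, together with the trivial bound by $\|\nabla w\|_{L^2(q)}^2$, give
$$\int_q|\mathbb E_j\nabla w|^2\le C2^j\|w\|_{L^2(q)}\|\nabla w\|_{L^2(q)}.\tag{4.8}$$
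Compare $a(q,t)$ with $a(q,t')$ by applying (4.8) to $w=d(t)-d(t')$. Average over $t'\in I^l$, and use (H1), (H2) and (4.7). The result is
$$\int_{I'}\sum_qp_l\,a\,dt\le Cn^{-2}+C\sum_{j\ge J}2^j\,4^{3(l-j)/4}\le Cn^{-2}+C_l2^{-J/2}.\tag{4.9}$$

**Step 4: choice of the grid.** Call an index $l$ *central* for $q$ if $q$ lies in the concentric half-cube of $q^l$. Choose the shift uniformly at random in $[0,1]^3$, and condition on the grid of generation $j$. This determines $a(q,t)$, while the binary digits that locate $q$ in its ancestors are independent and uniform.

Centrality means that two consecutive digits differ in each coordinate. These events are independent for different $l$ and have probability $1/8$. By Chebyshev's inequality, the probability that fewer than $n/16$ of our $n$ indices are central is at most $28/n$. Since $\sum_qa(q,t)\le C_0$, there is a shift for which such cubes contribute at most $C/n$ to $\int_{I'}\sum_qa\,dt$. Fix this shift.

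Call $(q,t)$ *typical* if at least $n/16$ indices are central and $\frac1n\sum_lp_l\le\frac1{128}$. By (4.9), for $J$ large depending on $n$,
$$\int_{I'}\sum_{(q,t)\text{ not typical}}a(q,t)\,dt\le C/n.\tag{4.10}$$

For a typical pair, at least $n/32$ indices are central and satisfy $p_l\le\frac14$. Fix such an index. Then $q$ is not quiet during at least half of the middle half of $I^l$. At these times, the smallness in (H4) fails on the ball of radius $\vartheta2^{l-j}\ge n2^{-j}$ concentric with $q$. Hence $Q^l$ is either active or contained in $Z'$.

**Step 5: conclusion.** Let $Z$ be the union of the active cells with $|H_Q|\le\beta$. Summing over the maximal ones, for every test field $\phi$ we get
$$\Big|\iint_Zf\cdot\phi\Big|\le C(\beta+2^{-J_0})\|\phi\|_{C^1}.\tag{4.11}$$

Let $Z''$ be the set of points that lie in at least $n/32$ active cells with $|H_Q|>\beta$. By (4.4), $\mu(Z'')\le32C_1/(n\beta^2)$. Fix $n\ge1/\beta$ so large that this is at most $\beta$. Every cell used to define $Z$, $Z'$ or $Z''$ has $\mu(Q)\ge cr^3$. Therefore $Z^*=Z\cup Z'\cup Z''$ satisfies $|Z^*|\le C_\beta4^{-J_0}$.

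By Step 4, $q\times\{t\}\subset Z^*$ for every typical pair. So on $K\setminus Z^*$ the Haar expansion of $\nabla d_k-\mathbb E_J\nabla d_k$ involves only pairs that are not typical. Orthogonality, (4.10) and (4.3) give
$$\iint_{K\setminus Z^*}|\nabla d_k-\mathbb E_J\nabla d_k|^2\le C\beta,\qquad\iint_{Z'\cup Z''}|\nabla d_k|^2\le2\beta .$$
For the limit map $d$, both $\iint_{Z^*}|\nabla d|^2$ and $\iint_K|\nabla d-\mathbb E_J\nabla d|^2$ are at most $\beta$ when $J$ is large. For fixed $J$, (4.8) gives $\mathbb E_J\nabla(d_k-d)\to0$ in $L^2(K)$. These statements are uniform in the shift. Hence
$$\limsup_k\|\mathbf 1_{Z^c}\nabla d_k-\nabla d\|^2_{L^2(K)}\le C\beta .$$
Together with (4.11), a diagonal choice $\beta\to0$ proves the theorem. ∎

## 5. Existence: the first part of Theorem A

We need approximate solutions whose directors are tame and stationary, and which obey a sharp energy inequality. We use minimizing movements together with a variant of De Giorgi's interpolation argument [AGS, Chapter 3]. The treatment of inertia is related to [BKS].

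### 5.1 The scheme

Fix $\tau>0$. Let $\mathcal J$ be an even mollifier at scale $\tau^{1/10}$, acting on velocities extended by zero. Start from $(v^0,d^0)=(v_0,d_0)$. Given $(v^n,d^n)$, put
$$c^n=\mathcal J\big((\mathcal Jv^n\cdot\nabla)\mathcal Jv^n\big),\qquad\tilde v=v^n-\tau c^n .$$
Since $\int c^n\cdot v^n=0$ and $\|c^n\|_2\le C\tau^{-1/4}\|v^n\|_2^2$,
$$\|\tilde v\|_2^2\le\|v^n\|_2^2+C\tau^{3/2}\|v^n\|_2^4.\tag{5.1}$$

Let $u\in\mathbf V$, and let $d\in H^1(\Omega;\mathbb S^2)$ have the prescribed trace. Set $Y=(\mathsf Du,\,d-d^n+L_{d^n}u)$ and, for $0<s\le\tau$,
$$\mathcal Q(u,d)=\frac12\int\mathcal B_{d^n}(Y,Y)+\frac{\|u\|_2^2}{2\tau}\in[0,\infty],\qquad \mathcal G_s(u,d)=E(d)-\frac1\tau\int u\cdot\tilde v+\frac1s\mathcal Q(u,d).$$
By Korn's inequality and the direct method, $\mathcal G_s$ has a minimizer $(sv_s,d_s)$. The minimum $\Phi(s)$ is nonincreasing, and $\Phi(s)\le\mathcal G_s(0,d^n)=E(d^n)$. Write
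$$N_s=\frac{d_s-d^n}s+L_{d^n}v_s,\qquad X_s=(\mathsf Dv_s,N_s),\qquad g_s=g_{d^n}(X_s).$$

Variation in $u$ gives, for divergence-free test fields $\phi$,
$$\int\Big(\frac{v_s-v^n}\tau+c^n+(\nabla d^n)^Tg_s\Big)\cdot\phi+\sigma_{d^n}(X_s):\nabla\phi=0.\tag{5.2}$$
The part of $\mathcal Q$ that is quadratic in $d$ is $\frac{\gamma_1}2\int|d|^2$, which is constant. By Lemma 2.2, $d_s$ is therefore tame and stationary with field $\Pi_{d_s}g_s$.

We have $\Phi(s')\le\mathcal G_{s'}(sv_s,d_s)$, with equality at $s'=s$. So wherever $\Phi$ is differentiable,
$$-\Phi'(s)=\frac12\int\mathcal B_{d^n}(X_s,X_s)+\frac{\|v_s\|_2^2}{2\tau}.$$
Since $\int_0^\tau(-\Phi')\le E(d^n)-\Phi(\tau)$, there is such a point $s_*$ with $-\tau\Phi'(s_*)\le E(d^n)-\Phi(\tau)$. Define
$$v^{n+1}=v_{s_*},\qquad d^{n+1}=d_\tau .$$
Writing out $\Phi(\tau)$ and completing the square gives
$$\begin{aligned}E(d^{n+1})+\tfrac12\|v^{n+1}\|_2^2&+\tfrac12\|v_\tau-\tilde v\|_2^2\\&+\frac\tau2\int\big[\mathcal B_{d^n}(X_\tau,X_\tau)+\mathcal B_{d^n}(X_{s_*},X_{s_*})\big]\le E(d^n)+\tfrac12\|\tilde v\|_2^2 .\end{aligned}\tag{5.3}$$
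By (5.1) and induction, for small $\tau$ the energy stays bounded on any fixed interval $[0,T]$. The accumulated error from (5.1) is $O(\tau^{1/2})$.

### 5.2 Compactness

For $t\in(n\tau,(n+1)\tau]$ put $v^-=v^n$, $d^-=d^n$ and $c=c^n$. Use the superscripts $+$ and $*$ for the quantities at $s=\tau$ and $s=s_*$. Let $\hat v,\hat d$ be the piecewise linear interpolants of $v^n,d^n$.

By (5.3), $v^+$ and $v^*$ are bounded in $L^\infty_tL^2_x\cap L^2_tH^1_x$, and $N^+$ and $N^*$ are bounded in $L^2$. Hence
$$\partial_t\hat d=N^+-L_{d^-}v^+\qquad\text{and}\qquad\frac{d^*-d^-}{s_*}=N^*-L_{d^-}v^*\tag{5.4}$$
are bounded in $L^2_tL^{3/2}_x$. By (5.2), $\partial_t\hat v$ is bounded in $L^2_t$ with values in the dual of the $H^3$-closure of the divergence-free test fields. Also $v^+-v^-\to0$ in $L^2$, by (5.3).

By the Aubin–Lions and Arzelà–Ascoli theorems, there is a sequence $\tau\to0$ along which the following hold on each $[0,T]$.

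- All the velocities converge in $L^2$ to a single $v$, and all the directors to a single $d$.
- The pair $(v,d)$ is weakly continuous and takes the data. For each $t>0$, $(v^*,d^+)(t)\rightharpoonup(v,d)(t)$ in $L^2\times H^1$.
- $c\rightharpoonup(v\cdot\nabla)v$ in $L^{5/4}$, locally in $t>0$.
- $N^+\rightharpoonup N=\partial_td+L_dv$ and $N^*\rightharpoonup N'$ in $L^2$.

By (5.4), $d^*-d^-\to0$ in $L^2_tL^3_x$. Hence
$$N^*\cdot d^-=-\frac{|d^*-d^-|^2}{2s_*}\to0\quad\text{in }L^1 .$$
So $N'\perp d$, and likewise $N\perp d$.

Each of the families $d^-,d^+,d^*$ satisfies (H1)–(H4) locally in $\Omega\times(0,\infty)$, with $e$ its Dirichlet density and $h$ its field:

- (H1) and (H3) follow from (5.3) and stationarity.
- (H2) holds because, by (5.4), each family has bounded variation in time with values in $L^{3/2}$, and $\|w\|_2\le\|w\|_{3/2}^{3/4}\|w\|_\infty^{1/4}$.
- (H4) follows from Theorem 3.1 and Lemma 2.1, if $\varepsilon_*+\sqrt{\varepsilon_*}\le\varepsilon_0$.

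### 5.3 Passage to the limit

*Director equation.* Let $\Gamma(z,P)=\sum_jP_j\times W_{P_j}+z\times W_z$, which is quadratic in $P$. The equation for $d^+$, tested with $\zeta\times d^+$, reads
$$f:=\Gamma(d^+,\nabla d^+)+d^+\times g^+=\sum_j\partial_j\big(d^+\times W_{P_j}(d^+,\nabla d^+)\big).$$
This has the form (4.2) with $V=0$. Take the sets $Z_k$ from Theorem 4.1. The part of $f$ on $Z_k$ tends to zero in distributions. On the complement the gradients converge strongly, so that part tends to $\Gamma(d,\nabla d)+d\times g_d(\mathsf Dv,N)$. The right side is linear in the gradient and also passes to the limit. This proves (1.2).

The same argument for $d^*$ gives the same equation with $N'$ in place of $N$. Thus $d\times(N-N')=0$, and so $N'=N$.

*Momentum equation.* Equation (5.2) at $s=s_*$ has the form (4.2) with
$$f=-(\nabla d^-)^Tg^*-c,\qquad\sigma=\sigma_{d^-}(X^*),\qquad V=\hat v.$$
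Apply Theorem 4.1 to $d^-$. Since $\mathbf 1_{Z_k^c}\nabla d^-$ converges strongly and $g^*\rightharpoonup g$ weakly in $L^2$, we obtain $f\to-(\nabla d)^Tg-(v\cdot\nabla)v$ in distributions. This proves (1.1).

*Energy inequality.* Both $X^+$ and $X^*$ converge weakly to $X$. Sum (5.3) and use lower semicontinuity.

*Partial regularity.* By Fatou's lemma, for a.e. $t$ a subsequence of the measures $(|\nabla d^+|^2+|g^+|^2)(t)\,dx$ converges to a finite measure $\mu_t$. Let $\Sigma_t$ be the set of points near which $d(t)$ is not of class $H^2$. By (H4), $\mu_t(\overline B_r(x))\ge\varepsilon_*r$ for $x\in\Sigma_t$ and all small $r$. Hence $\mathcal H^1(\Sigma_t)<\infty$. ∎

## 6. Proof of Theorem B

By the maximum principle, $|d_\epsilon|\le1$ [LW1, Lemma 2.1]. Put
$$\lambda=\epsilon^{-2}(1-|d_\epsilon|^2),\quad h=\Delta d_\epsilon+\lambda d_\epsilon,\quad e=|\nabla d_\epsilon|^2+\tfrac12\epsilon^2\lambda^2,\quad S=\tfrac12e\,\mathrm{Id}-(\nabla d_\epsilon)^T\nabla d_\epsilon .$$
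The energy inequality gives (H1). It also bounds $\partial_td_\epsilon$ in $L^2_tL^{3/2}_x$, which gives (H2). For a.e. $t$ we have $u=d_\epsilon(t)\in H^2_{\rm loc}$ and $\operatorname{div}S=-(\nabla u)^Th$, which gives (H3).

**Verification of (H4).** We have $\operatorname{tr}S\ge e/2\ge\nu\cdot S\nu$ for unit vectors $\nu$. Testing $\operatorname{div}S$ with the radial field shows, as in [LW1, Lemma 3.1], that
$$r\mapsto\Big(\frac1r\int_{B_r(y)}e\Big)^{1/2}+2\sqrt r\,\|h\|_{L^2(B_R(x))}$$
is nondecreasing for $y\in B_{R/2}(x)$ and $r\le R/2$.

Assume the hypothesis of (H4), and rescale a ball $B_s(y)\subset B_{R/10}(x)$ to $B_1$. Keep the notation $u,e,h,\lambda,\epsilon$. All balls with centre in $B_1$ and radius $r\le1$ then satisfy
$$r^{-1}\int_{B_r}e+r\int_{B_r}|h|^2\le C\varepsilon_*.\tag{6.1}$$
If $\epsilon\ge1$, then $\lambda^2\le2e$, and (4.1) is the interior estimate for the Laplacian.

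Suppose $\epsilon<1$. Apply the previous case on balls of radius $\epsilon$. On the concentric half-balls, $u$ has oscillation at most $C\sqrt{\varepsilon_*}$, and $(1-|u|^2)^2$ has mean at most $C\varepsilon_*$. Hence $|u|\ge\frac12$ on $B_1$ if $\varepsilon_*$ is small. Moreover,
$$-\tfrac12\epsilon^2\Delta\lambda+|u|^2\lambda=|\nabla u|^2+u\cdot h .$$
Test this with $\chi^2\lambda$ for a cutoff $\chi$, and use $\epsilon^2\lambda^2\le2e$ and $\Delta u=h-\lambda u$. For $\frac12\le a<b\le1$ we obtain
$$\int_{B_a}|\nabla^2u|^2\le C\int_{B_b}\big(|\nabla u|^4+|h|^2+(b-a)^{-2}e\big).\tag{6.2}$$

Next let $F=\chi\nabla u$, and let $\mathcal M$ be the maximal operator. Following Hedberg's argument, (6.1) gives $|F|\le Cr\mathcal M(\nabla F)+C\sqrt{\varepsilon_*}/r$ for all $r>0$. Optimizing in $r$ gives $|F|^2\le C\sqrt{\varepsilon_*}\,\mathcal M(\nabla F)$. Hence
$$\int_{B_a}|\nabla u|^4\le C\varepsilon_*\int_{B_b}\big(|\nabla^2u|^2+(b-a)^{-2}e\big).\tag{6.3}$$
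For small $\varepsilon_*$, (6.2), (6.3) and the standard iteration lemma give (4.1).

**The limit.** By the Aubin–Lions theorem, a subsequence converges in $L^2_{\rm loc}$ to a weakly continuous pair $(v,d)$ with $|d|=1$. Also $h\rightharpoonup g=\partial_td+(v\cdot\nabla)d$ in $L^2$. The identity $d_\epsilon\times h=\operatorname{div}(d_\epsilon\times\nabla d_\epsilon)$ passes to the limit and gives (1.2).

The momentum equation has the form (4.2) with
$$f=-(\nabla d_\epsilon)^Th-(v_\epsilon\cdot\nabla)v_\epsilon,\qquad\sigma=\nabla v_\epsilon,\qquad V=v_\epsilon.$$
Theorem 4.1 gives (1.1), exactly as in Section 5.3. The energy inequality follows by lower semicontinuity.

**Proof of (1.5).** We use a restarting argument familiar from dissipative solutions of the Euler equations. Let
$$\Xi(t)=\mathcal E(0)-\mathcal E(t)-\int_0^t\!\!\int\mathcal B(X,X)\ge0 .$$
This function is upper semicontinuous and $\Xi(0)=0$. The energy inequality for (1.3) gives $\limsup\|\nabla(d_\epsilon-d)(t)\|_2^2\le2\Xi(t)$ for a.e. $t$.

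We have shown that $(\nabla d_\epsilon)^Th\to(\nabla d)^Tg$ in distributions. Passing to the limit in $\operatorname{div}S=-(\nabla d_\epsilon)^Th$ therefore bounds the left side of (1.5) by $2\int\Xi\,\|\nabla\phi\|_\infty\,dt$.

At the first time at which $\Xi\ge\eta/2$, if there is one, restart the construction from the current state. This time is positive, and by then the energy has dropped by at least $\eta/2$. So there are only finitely many restarts. The concatenation is a weak solution that satisfies (1.5). ∎

## 7. Weak–strong uniqueness: the second part of Theorem A

We use a relative energy, as in [La2]. Let $(\bar v,\bar d)$ be the smooth solution, and mark its associated quantities with bars. Put
$$u=v-\bar v,\qquad w=d-\bar d,\qquad Y=X-\bar X,\qquad y=\|u\|_2^2+\|w\|_{H^1}^2 .$$
Write $\simeq$ for equality up to terms bounded by $C(y+\sqrt y\,\|Y\|_2)$. Note that $\|\nabla u\|_2\le C\|Y\|_2$ and $\|g-\bar g\|_2\le C(\|Y\|_2+\|w\|_2)$. Since $W$ is a positive quadratic form in $P$,
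$$\mathcal R:=\tfrac12\|u\|_2^2+E(d)-E(\bar d)-E'(\bar d)[w]\ge cy-C\|w\|_2^2.\tag{7.1}$$

There is a smooth function $\lambda$ with $E'(\bar d)[\xi]=\int(\lambda\bar d-\bar g)\cdot\xi$ for $\xi\in H^1_0$. Set $\zeta=\bar d\times\partial_t\bar d$, so that $\partial_t\bar d=\zeta\times\bar d$. By density in $W^{1,4}_0$, both $\zeta$ and $\bar v$ are admissible test fields. Taylor's formula gives
$$E'(d)[\zeta\times d]-E'(\bar d)[\zeta\times\bar d]\simeq E''(\bar d)[\partial_t\bar d,w]+E'(\bar d)[\zeta\times w].$$
Insert (1.2) for both solutions, and use $\bar d\cdot(\zeta\times w)=-d\cdot\partial_t\bar d$. This yields
$$E''(\bar d)[\partial_t\bar d,w]\simeq\int(\bar g-g+\lambda d)\cdot\partial_t\bar d .$$
Since $d\cdot\bar d=1-\frac12|w|^2$, it follows that
$$\frac{\rm d}{{\rm d}t}\Big(E(\bar d)+E'(\bar d)[w]+\frac12\int\lambda|w|^2\Big)\simeq\int\big(\bar g\cdot\partial_t\bar d-g\cdot\partial_t\bar d-\bar g\cdot\partial_td\big).\tag{7.2}$$

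Test the momentum equation for $v$ with $\bar v$, and the one for $\bar v$ with $v$ and with $\bar v$. The convective terms combine to $-\int((u\cdot\nabla)\bar v)\cdot u\simeq0$. Combine these identities with (7.2) and the energy inequality. Up to terms $\simeq0$, we find that $\mathcal R-\frac12\int\lambda|w|^2$ is at most the time integral of
$$\int\Big[-\mathcal B_d(Y,Y)+(\mathcal B_{\bar d}-\mathcal B_d)(\bar X,Y)+(g-\bar g)\cdot L_w\bar v-\bar g\cdot L_wu\Big]\simeq-\int\mathcal B_d(Y,Y).$$

Finally, $\partial_tw=N-\bar N-L_wv-L_{\bar d}u$ and $\int w\cdot L_wv=0$. Hence $\frac{\rm d}{{\rm d}t}\|w\|_2^2\simeq0$. Add a large multiple of $\|w\|_2^2$, and use (7.1) and Young's inequality. This gives $y(t)\le C\int_0^ty$, so $y\equiv0$ on $[0,T]$. ∎
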